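\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amssymb,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fol}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\db}{\bar\partial}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}

\begin{document}

\title[Single-valued solutions and invariant surfaces]{Single-valued solutions and integrability on invariant surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 34M05, 37F75; Secondary 32S65, 34M45.}
\keywords{Semicomplete vector fields; foliations of general type; foliated projective structures; Halphen systems}

\begin{abstract}
Let $X$ be a meromorphic vector field with single-valued solutions on a complex manifold of any dimension. We prove that the foliation induced by $X$ on an invariant algebraic surface is never of general type, and that every other foliation of a projective surface arises in this way. When a non-pluripolar set of solutions is meromorphic on $\C$, we determine the exceptions to Liouvillian integrability on invariant surfaces. We also prove that a quasihomogeneous vector field on $\C^3$, of non-zero weight and with single-valued solutions, has a rational first integral or is of Halphen type.
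\end{abstract}

\maketitle

\section{Introduction}

Painlev\'e asked for a description of the algebraic differential equations whose solutions are single-valued. For vector fields on surfaces the answer is known \cite{GR,G3}. In higher dimensions one first has to understand the dynamics on invariant surfaces, such as divisors of poles and exceptional divisors over singular points. This paper determines which foliations occur on these surfaces.

Throughout, $X\not\equiv0$ is a meromorphic vector field on a connected complex manifold $M$, and $\fol$ is the associated foliation. We call $X$ \emph{semicomplete} if its solutions are single-valued (see Section~\ref{s:prelim}); they may have essential singularities and natural boundaries. An \emph{invariant surface} is an irreducible compact analytic surface $N\subset M$, bimeromorphic to a projective one, invariant by $\fol$ and not contained in ${\rm Sing}(\fol)$. The induced foliation $\fol_N$ is considered up to birational equivalence. It is of \emph{general type} if its canonical bundle is big on a model with reduced singularities.

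Our starting point is Theorem~A of Rebelo and Reis \cite{RR}. There $M$ is projective of dimension $n$, the solutions that are meromorphic on $\C$ fill a set of Hausdorff dimension greater than $2n-2$, and it is asserted that every $\fol_N$ has a Liouvillian first integral. We replace meromorphy by single-valuedness, drop all assumptions on $M$, and obtain a converse.

\medskip
\noindent{\bf Theorem A}. {\sl Let $X$ be semicomplete and let $N$ be an invariant surface. Then $\fol_N$ is not of general type. It is therefore birationally equivalent to one of the following:
\begin{itemize}
\item[(a)] a rational, elliptic or isotrivial fibration;
\item[(b)] a finite quotient of the foliation defined by a holomorphic vector field on a projective surface;
\item[(c)] a Riccati or a turbulent foliation;
\item[(d)] a Hilbert modular foliation, a case which requires $\dim M\geq4$.
\end{itemize}
In particular, $\fol_N$ has a first integral which is either Liouvillian or the ratio of two solutions of a rank two linear system with rational coefficients.

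Conversely, every foliation of a projective surface which is not of general type is birationally equivalent to $\fol_N$ for some semicomplete $X$ on a projective manifold of dimension five.}
\medskip

The hypothesis is bimeromorphically invariant, so the theorem applies in every model of $M$. It covers, for instance, complete holomorphic vector fields on non-K\"ahler manifolds, such as the Halphen fields of \cite{G1}. These have hyperbolic leaves on invariant surfaces, which puts them beyond the method of \cite{RR}.

For meromorphic solutions the list is shorter.

\medskip
\noindent{\bf Theorem B}. {\sl Let $M$ be projective, and assume that the set of points whose solution extends meromorphically to $\C$ is not pluripolar. Then it contains every point at which $X$ is holomorphic, and $X$ is semicomplete. On each invariant surface $N$, the foliation $\fol_N$ has a Liouvillian first integral unless, up to birational equivalence and a covering of degree at most two, it is given by an equation
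\begin{equation}\label{e:ric}
dy/dz=ay^2+by+c,\qquad a,b,c\in\C[z,z^{-1}],\quad a\neq0,
\end{equation}
with no algebraic solution. Every such equation occurs, and none has a Liouvillian first integral.}
\medskip

Sets of Hausdorff dimension greater than $2n-2$ are not pluripolar, so the hypothesis of \cite{RR} is a special case of that of Theorem~A. The exceptions in Theorem~B include $dy/dz=y^2+z$. Thus the Liouvillian assertion of \cite[Theorem~A]{RR} needs a correction. The argument given there controls the monodromy of a Riccati foliation, which does not suffice in the presence of irregular singularities.

A principal motivation in \cite{RR} is the study of homogeneous vector fields on $\C^3$. Guillot \cite[\S1 and \S2.3]{G2} observed that all known semicomplete quadratic ones without a first integral are of Halphen type, and suggested that there may be no others. We confirm this in every degree greater than one, and more generally for arbitrary weights.

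\medskip
\noindent{\bf Theorem C}. {\sl Let $X$ be a semicomplete rational vector field on $\C^3$ with $[E,X]=kX$, where $E=\sum a_iz_i\,\partial/\partial z_i$, $a_i\in\Z$, and $k\neq0$. Put $H=E/k$. Then $X$ has a non-constant rational first integral, or it is of Halphen type: there is a rational vector field $X^-$, generically independent from $X$ and $H$, such that $[H,X^-]=-X^-$ and $[X^-,X]=2H$.}
\medskip

\noindent{\bf Outline of the paper}. Guillot and Rebelo \cite{GR} showed that a semicomplete vector field induces uniformizable affine structures on the leaves of its invariant divisors. In higher codimension this construction depends on a normal direction. In Section~\ref{s:normal} we use Painlev\'e's rescaling method and average over the normal directions in which the rescaled field vanishes. The result is a projective structure along $\fol_N$ with a property that we call planarity.

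Section~\ref{s:general} shows that foliations of general type carry no planar structure. The closest earlier results are due to Deroin and Guillot. They proved index formulae for holomorphic foliated projective structures \cite{DG1}. They then excluded general type, in even dimension, for \emph{strongly} uniformizable holomorphic structures on foliations whose singularities are all non-degenerate and non-dicritical \cite[Corollary~5]{DG2}. We follow their idea of computing the square of the canonical class by residues. We must, however, allow poles, arbitrary singularities and domains that are not simply connected, so that the residues need not vanish. We show that they are non-positive and that they account for the negative part of a Zariski decomposition, by adapting McQuillan's description of that part \cite{Mc2,Br}. The outcome, Theorem~\ref{t:main}, also answers for rational structures a question of Deroin recorded in \cite[\S1]{ERR}. Theorems~A, B and C are derived in Section~\ref{s:proofs}.

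\section{Vector fields, foliations, and projective structures}\label{s:prelim}

Where $X$ is holomorphic and non-zero, its orbits carry the time form $dT$ defined by $dT(X)=1$. Call a path in such an orbit \emph{bad} if its endpoints are distinct and $\int dT=0$ along it. Then $X$ is semicomplete if and only if there is no bad path \cite{Re}. The next two lemmas are known \cite{Re,GR}.

\begin{lemma}\label{l:closed}
If the points at which no bad path starts are dense, or if $X$ is semicomplete outside a proper analytic subset, then $X$ is semicomplete.
\end{lemma}

\begin{proof}
A bad path is obtained by following the flow along a loop in $\C$. The same loop gives bad paths from all nearby points. In the second case we may thus take both endpoints outside the analytic subset. The orbit then meets this subset in a discrete set, which a homotopy avoids.
\end{proof}

\begin{lemma}\label{l:curve}
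A semicomplete meromorphic vector field on a connected Riemann surface $L$ has no poles. If it has a zero, it is the pull-back of a holomorphic vector field on $\PP^1$ by an injective holomorphic map $w:L\to\PP^1$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the group of periods of $dT$. Away from zeros and poles, the primitive $T$ is an injective map to $\C/\Lambda$. Hence $\Lambda$ is discrete, and there is no pole, since $T$ would ramify there. A neighborhood of a zero has infinite area for $|dT|^2$, so if there is a zero then $\C/\Lambda$ is $\C$ or $\C^*$. The injective function $T$ then extends across the zeros to the required map $w$.
\end{proof}

Now let $\G$ be a foliation on a smooth projective surface $S$, with canonical bundle $K$. Let $Y$ be a vector field tangent to $\G$. For a function $w$ on a leaf, $\{w\}_Y$ denotes its Schwarzian derivative with respect to the time of $Y$. As in \cite{DG1}, a (rational) \emph{projective structure} $Q$ assigns a rational function $Q_Y$ to each non-zero rational $Y$, subject to
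\begin{equation}\label{e:rule}
Q_{gY}=g^2Q_Y+gY^2g-\tfrac12(Yg)^2 .
\end{equation}
This rule also defines $Q_Y$ for local vector fields. The poles of $Q$ are those of $Q_Y$ for local generators $Y$ of $\G$, and its charts are the solutions of $\{w\}_Y=Q_Y$. An \emph{affine structure} is given by functions $\eta_Y$ with $\eta_{gY}=g\eta_Y+Yg$. Its charts solve $Y^2t=\eta_YYt$, and it defines the projective structure $Q_Y=Y\eta_Y-\frac12\eta_Y^2$.

In the next definition, $\Sigma$ is a curve containing ${\rm Sing}(\G)$ and the poles of the structure, and $L_x$ is the leaf of $\G|_{S\setminus\Sigma}$ through $x$.

\begin{defi}\label{d:planar}
The structure is \emph{uniformizable} if, for some $\Sigma$, a path in a leaf $L_x$ is closed whenever a chart continued along it takes the same value at both ends.

It is \emph{planar} if there are $\Sigma$, an integer $m$ and a dense subset $\mathcal A\subset S\setminus\Sigma$ with the following property. For each $x\in\mathcal A$ there are a connected covering $(\widehat L,\hat x)\to(L_x,x)$ and injective holomorphic maps $w_1,\dots,w_m:\widehat L\to\PP^1$ such that
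$$Q_Y(x)=\frac1m\sum_{j=1}^m\{w_j\}_Y(\hat x).$$
\end{defi}

Both properties survive when $\Sigma$ is enlarged, so they are birationally invariant. The developing map of a uniformizable structure is injective on the monodromy covering \cite[\S2.1]{DG2}. Hence uniformizable structures are planar, with $m=1$.

We use \cite{Br} for the standard theory of foliated surfaces, including the following classification, due to Miyaoka, McQuillan, Mendes and Brunella.

\begin{theorem}[{\cite[Ch.~7--9]{Br}, \cite{Mc2}}]\label{t:class}
Let $\G$ have reduced singularities. If $K$ is not pseudo-effective, $\G$ is a rational fibration. If $K$ is pseudo-effective but not big, one of the following holds.
\begin{itemize}
\item[(i)] $\kappa(K)=0$. The zeros of a non-zero section $s$ of $mK$ are invariant curves. The multivalued vector field $W=s^{-1/m}$ is holomorphic on a smooth projective model $S'$ of the cyclic covering that it defines.
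\item[(ii)] $\kappa(K)=1$. Then $\G$ is an elliptic or isotrivial fibration, or it is Riccati or turbulent with respect to the Iitaka fibration of $K$.
\item[(iii)] $\kappa(K)=-\infty$, and the positive part of $K$ is not numerically trivial. Then $\G$ is Hilbert modular: it is birationally the foliation $dz_2=0$ on $\Gamma\backslash\HH^2$, for an irreducible lattice $\Gamma\subset{\rm PSL}(2,\mathbb R)^2$.
\end{itemize}
\end{theorem}

Finally, we recall the Kraus--Nehari inequality \cite{Ne}: if $w$ is meromorphic and injective on $|\tau|<R$, its Schwarzian derivative at $0$ has modulus at most $6/R^2$.

\section{The normal bundle of an invariant surface}\label{s:normal}

The purpose of this section is to prove the following proposition.

\begin{prop}\label{p:normal}
If $X$ is semicomplete, $\fol_N$ carries a planar projective structure. If $\dim M\leq3$, it carries a uniformizable affine structure.
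\end{prop}

Let $N^\circ\subset N$ be a Zariski open set, to be shrunk as needed, on which $N$ is smooth and $\fol$ is regular. Let $Y$ be a rational vector field which generates $\fol_N$ on $N^\circ$, and let $\nu\to N^\circ$ be the normal bundle. Linear holonomy lifts $Y$ to a fiberwise linear vector field $\widehat Y$ on $\nu$. For $v\in\nu_x$, the leaf $L_v$ of $\widehat Y$ is the covering of the leaf $L_x\subset N^\circ$ associated with the stabilizer of $v$. Let $\Gamma_x\subset{\rm GL}(\nu_x)$ be the linear holonomy group; it is countable.

Blow up $N\times\{0\}$ in $M\times\C$ and desingularize. The exceptional component dominating $N$ is a compact algebraic variety containing $\nu$ as a Zariski open set. Let $\lambda$ be the coordinate on $\C$. For a unique integer $k$, the vector field $\lambda^{-k}X$ has neither a zero nor a pole along this component. It restricts there to a rational vector field
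$$X_0=h\widehat Y,$$
with $h$ homogeneous of degree $k$ on the fibers of $\nu$. Explicitly, take coordinates in which $X=g(x_1,x_2,u)\,\partial/\partial x_1$ and $N=\{u=0\}$. Then the blow-up is $u=\lambda v$, and $X_0$ is obtained by replacing $g$ with its initial part in $u$.

On each level $\lambda\neq0$, the field $\lambda^{-k}X$ is a constant multiple of $X$. By Lemma~\ref{l:closed} it is semicomplete, and therefore so is $X_0$. By Lemma~\ref{l:curve}, the polar components of $h$ are invariant by $\widehat Y$. We shrink $N^\circ$ so that all components of ${\rm div}(h)$ dominate it and none contains a fiber of $\nu$.

\begin{proof}[Proof of Proposition~\ref{p:normal}]
\emph{Case 1: all components of ${\rm div}(h)$ are invariant.} This is automatic if $\nu$ has rank at most one, since $h$ is homogeneous. The function $\eta_Y=-\widehat Yh/h$ is regular on $\nu$ and homogeneous of degree zero, so it is a function on $N^\circ$. It defines an affine structure whose charts lift to the time functions of $X_0$. A path in $L_x$ whose development is closed lifts to a path with $\int dT=0$ in a leaf outside ${\rm div}(h)$. The lift is closed, hence so is the path. The structure is thus uniformizable.

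\emph{Case 2: $h$ has a non-invariant zero component $Z$}, of multiplicity $e$. Let $Z^\circ\subset Z$ be the dense Zariski open set where ${\rm div}(h)$ has smooth support and is transverse to $\widehat Y$. For $v\in Z^\circ$, Lemma~\ref{l:curve} gives an injective map $w_v:L_v\to\PP^1$ in which $X_0$ is a polynomial vector field of degree at most two. In terms of $q=\{w_v\}_{\widehat Y}$, this last property reads
\begin{equation}\label{e:third}
\widehat Y^3h+2q\,\widehat Yh+(\widehat Yq)\,h=0\quad\text{on }L_v .
\end{equation}
In particular $e\leq2$. Evaluating \eqref{e:third} at $v$, after one differentiation if $e=2$, we obtain
$$q_0(v):=\{w_v\}_{\widehat Y}(v)=-\frac{\widehat Y^{e+2}h}{2\,\widehat Y^eh}(v).$$
So $q_0$ is a rational function on $Z$.

For generic $x$, the hypersurface $Z_x=Z\cap\nu_x$ has a fixed number $m$ of irreducible components, each of which meets $Z^\circ$. Choose $R$ so that the solution of $Y$ through $x$ is injective on $|\tau|<R$. The Kraus--Nehari inequality gives $|q_0|\leq6/R^2$ on $Z_x\cap Z^\circ$. Hence $q_0$ is constant on each component of $Z_x$. Let $Q_Y(x)$ be the mean of these $m$ constants. It is the normalized trace of a function algebraic over $\C(N)$, so it is rational.

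It remains to put the $m$ injective maps on one covering. It suffices to find, for a dense set of $x$, a point of $Z^\circ$ with trivial stabilizer in $\Gamma_x$ on each component of $Z_x$. The corresponding leaves $L_v$ are then all isomorphic, as pointed coverings of $L_x$. As $\Gamma_x$ is countable, such a point exists unless the component is a hyperplane fixed pointwise by a non-trivial element of $\Gamma_x$.

Trivialize $\nu$ by parallel transport over a plaque consisting of generic points. The fixed hyperplanes then form a countable family independent of $x$. If one of them lay in $Z_x$ for uncountably many $x$ in the plaque, it would do so for all of them. It would then be a component of $Z_x$ along which $\widehat Y$ is tangent to $Z$, hence disjoint from $Z^\circ$. This contradicts genericity. So only countably many points of the plaque are excluded, and $Q$ is planar.
\end{proof}

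\section{Planar structures and foliations of general type}\label{s:general}

The central result of the paper is the following.

\begin{theorem}\label{t:main}
For a foliation $\G$ on a projective surface, the following are equivalent:
\begin{itemize}
\item[(1)] $\G$ carries a uniformizable projective structure;
\item[(2)] $\G$ carries a planar projective structure;
\item[(3)] $\G$ is not of general type.
\end{itemize}
\end{theorem}

Suppose that $Q$ is holomorphic near a singular point $p$, and let $Y=Y^1\partial_x+Y^2\partial_y$ be a local generator. Define the Grothendieck residue
$$r_p={\rm Res}_p\left[\begin{matrix}-2Q_Y\,dx\wedge dy\\ Y^1,\ Y^2\end{matrix}\right].$$
It equals $-2Q_Y(p)/(\lambda\mu)$ if $Y$ has non-zero eigenvalues $\lambda,\mu$. We call a smooth projective model of $(S,\G,Q)$ \emph{adapted} if:
\begin{itemize}
\item[(A1)] $\G$ has reduced singularities.
\item[(A2)] The polar set $D$ of $Q$ is a disjoint union of smooth curves $D_i$, which avoid ${\rm Sing}(\G)$ and are everywhere transverse to $\G$. In a flow box with $D_i=\{z=0\}$,
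\begin{equation}\label{e:pole}
Q_{\partial/\partial z}=\frac{1-\alpha_i^2}{2z^2}+O(1/z),\qquad\alpha_i\in\{0,\tfrac12,\tfrac13,\dots\}.
\end{equation}
\item[(A3)] Every $r_p$ is real and non-positive.
\end{itemize}
On such a model we put $\Delta=\sum(1-\alpha_i)D_i$ and $K_\Delta=K+\Delta$.

\begin{prop}\label{p:adapted}
A planar structure has an adapted model. It has no poles along invariant curves in any smooth model.
\end{prop}

\begin{prop}\label{p:index}
Under {\rm (A1)} and {\rm (A2)}, we have $K_\Delta^2=\sum_pr_p$.
\end{prop}

\begin{prop}\label{p:zariski}
Take an adapted model with the least Picard number, and assume that $K$ is pseudo-effective. In the Zariski decomposition $K_\Delta=P+A$, we have $P^2=0$, and $A$ is supported on invariant curves.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{t:main}, granting these propositions]
We know that (1) implies (2). Under (2), if $K$ is pseudo-effective then $K_\Delta$ is not big, so $K$ is not big either. This gives (3).

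Assume (3), and apply Theorem~\ref{t:class}.

For a rational or elliptic fibration, take $Y$ holomorphic on the generic fiber and set $Q_Y=0$. In case (i), set $Q_W=0$. This descends to $S$, because the deck group multiplies $W$ by constants. These structures are uniformizable because $Y$ and $W$ are complete on the leaves concerned.

For an isotrivial fibration of genus at least two, take the Fuchsian structure of the fibers. It is rational because the fibration becomes a product after a finite base change.

For a Riccati or turbulent foliation, the leaves are coverings of a hyperbolic Zariski open subset of the base. Pull back its Fuchsian structure, which is rational.

In case (iii), use the chart $z_1$. This structure is rational because $\Gamma$-invariant meromorphic functions extend across the cusps.

In the last three cases, a path with closed development lifts to a loop in $\HH$, and is therefore closed.
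\end{proof}

We begin the proof of Proposition~\ref{p:adapted} with two lemmas. In the first, $Q$ is planar and $\Sigma$, $\mathcal A$ are as in Definition~\ref{d:planar}.

\begin{lemma}\label{l:bound}
Let $Y$ be a holomorphic vector field tangent to $\G$ on an open set in which $\Sigma$ is invariant. If the solution through $x$ is defined and injective on $|\tau|<R$, then $Q_Y$ is holomorphic at $x$ and $|Q_Y(x)|\leq6/R^2$.
\end{lemma}

\begin{proof}
For $x\in\mathcal A$, the disc avoids $\Sigma$ and lifts to $\widehat L$, so the Kraus--Nehari inequality applies to each $w_j$. For general $x$, the hypothesis holds at all nearby points with any $R'<R$. The lemma follows from the density of $\mathcal A$.
\end{proof}

\begin{lemma}\label{l:limit}
Let $f_k$ be meromorphic functions on discs exhausting $\C$, such that $f_k(\tau)=f_k(\tau')$ implies $\tau-\tau'\in2\pi i\Z$. Along a subsequence, their Schwarzian derivatives at $0$ converge to $-1/(2n^2)$, for some $n\in\{1,2,\dots,\infty\}$.

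Suppose moreover that $f_k(\tau)=f_k(\tau')$ is equivalent to $\tau-\tau'\in2\pi i\,n_k\Z$, where $n_k=\infty$ means $\tau=\tau'$. Then $n_k\to n$ along this subsequence.
\end{lemma}

\begin{proof}
Each $f_k$ is injective on discs of radius $\pi$. So a subsequence of the Schwarzian derivatives converges to a bounded entire function, that is, to a constant $-c^2/2$. After M\"obius normalizations, $f_k$ converges to $e^{c\tau}$, or to $\tau$ if $c=0$.

If $c\neq0$, Hurwitz's theorem gives $\tau_k\to2\pi i/c$ with $f_k(\tau_k)=f_k(0)$. Hence $c=\pm1/n$ with $n$ an integer, and under the second hypothesis $n_k$ divides $n$ for large $k$. Conversely, if $n_k$ takes a finite value $n'$ infinitely often, the limit has period $2\pi i\,n'$. Then $c\neq0$ and $n$ divides $n'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:adapted}]
Lemma~\ref{l:bound} excludes poles along invariant curves. Reduce the singularities of $\G$ and add the exceptional curves to $\Sigma$. Further blow-ups create only invariant curves. After finitely many of them, the non-invariant components of $\Sigma$ are smooth, disjoint, and transverse to $\G$ at every point. By Hartogs' theorem, $Q$ is holomorphic away from these components.

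\emph{The poles.} Let $q$ be a generic point of such a component. Take a flow box $(z,y)$ around $q$ in which the component is $\{z=0\}$, and put $Y=z\,\partial/\partial z$. By Lemma~\ref{l:bound}, $Q_Y$ is bounded, hence holomorphic at $q$.

Let $x_k=(z_k,y_k)\in\mathcal A$ tend to $q$. The lift of $\tau\mapsto(z_ke^\tau,y_k)$ to the covering attached to $x_k$ identifies exactly the times that differ by $2\pi i\,n_k\Z$, for some $n_k\in\{1,2,\dots,\infty\}$. Apply Lemma~\ref{l:limit} to each $w_j$. We find that $n_k\to n$, where $Q_Y(q)=-1/(2n^2)$. By continuity, $n$ is constant along the component, and \eqref{e:rule} gives \eqref{e:pole} with $\alpha=1/n$.

If $n=1$, then for all $x\in\mathcal A$ near $q$ the punctured plaque through $x$ lifts injectively to $\widehat L$. Each $w_j$ then extends injectively across the puncture. So $Q_{\partial/\partial z}$ is bounded and there is no pole. This proves (A2).

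\emph{The singular points.} Near a singular point $p$ the curve $\Sigma$ is invariant. There are three cases.

Suppose that $\lambda\mu\neq0$ and $\lambda/\mu$ is not a negative real number. Then $\lambda/\mu\notin\mathbb Q$, and $Y$ is linearizable by Poincar\'e's theorem. Solutions through points off the axes are injective, on discs whose radii tend to infinity as the point tends to $p$. So $Q_Y(p)=0$ and $r_p=0$.

Suppose that $\lambda/\mu<0$. A smooth separatrix $\{x=0\}$ allows us to normalize $Y$ by $Yx=x$, so that $\lambda=1$ and $\mu<0$. A solution with $x\neq0$ can repeat a value only at times that differ by $2\pi i\Z$. Lemma~\ref{l:limit}, applied at points of $\mathcal A$ tending to $p$, gives $Q_Y(p)\in[-\frac12,0]$. Hence $r_p=-2Q_Y(p)/\mu\leq0$.

Suppose that $p$ is a saddle-node. We may take $Y=x^{l+1}\partial_x+b(x,y)\partial_y$, with $l\geq1$ and $b_y(p)\neq0$. Over a thin sector there is an invariant graph $y=f(x)$, with $f\to0$ at the vertex and $f'$ bounded \cite{HKM}. For $x$ on the bisector, the solution $x(1-l\tau x^l)^{-1/l}$ of $x'=x^{l+1}$ is injective and stays in the sector for $|\tau|<c|x|^{-l}$. Lemma~\ref{l:bound} gives $Q_Y=O(|x|^{2l})$ on the graph over the bisector, while $b=x^{l+1}f'$ there. Write $Q_Y=q_1(x)+b\,q_2(x,y)$ with $q_1,q_2$ holomorphic. Since $2l\geq l+1$, we get $q_1=O(x^{l+1})$. So $Q_Y$ lies in the ideal $(x^{l+1},b)$, and $r_p=0$.
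\end{proof}

The next proof is Bott's localization argument. Without poles and with suitably non-degenerate singularities, the formula is that of \cite{DG1}.

\begin{proof}[Proof of Proposition~\ref{p:index}]
Choose a Hermitian metric on $T_\G$ for which a generator has norm one near each singular point. For a local generator $Y$, put
$$\varphi=\log|Y|^2,\quad\Theta=\partial\db\varphi,\quad\eta=Y\varphi,\quad\beta=\db\eta=\iota_Y\Theta,$$
$$a=\partial\beta-\partial\varphi\wedge\beta,\qquad B=Y\eta-\tfrac12\eta^2-Q_Y .$$
When $Y$ is replaced by $gY$, the form $a$ is multiplied by $g$ and the function $B$ by $g^2$. Away from $D$ we have
$$\iota_Ya=\db B,\qquad\db a=\Theta\wedge\beta=\tfrac12\iota_Y(\Theta^2).$$

Outside $D\cup{\rm Sing}(\G)$, choose a smooth $T_\G$-valued $(1,0)$-form $\sigma$ with $\sigma(Y)=1$. Then $\iota_Y\db\sigma=0$, and $\omega=\sigma\wedge\iota_Y\omega$ for every $(2,2)$-form $\omega$. Consequently $(\db\sigma)^2=0$ and
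$$\db(\sigma\wedge a)=\sigma\wedge\db\sigma\wedge\db B-\tfrac12\Theta^2,\qquad\db(B\,\sigma\wedge\db\sigma)=-\sigma\wedge\db\sigma\wedge\db B .$$
So the global $(2,1)$-form $\Psi=\sigma\wedge a+B\,\sigma\wedge\db\sigma$ satisfies $d\Psi=-\frac12\Theta^2$. By Stokes' theorem,
$$K^2=\frac1{(2\pi i)^2}\int_S\Theta^2=\frac2{(2\pi i)^2}\lim\int_{\partial U}\Psi ,$$
as the neighborhood $U$ shrinks to $D\cup{\rm Sing}(\G)$. A partition of unity lets us prescribe $\sigma$ near this set.

Near a singular point, take $\sigma=(\overline{Y^1}dx+\overline{Y^2}dy)/(|Y^1|^2+|Y^2|^2)$. There $\Psi=-Q_Y\,\sigma\wedge\db\sigma$. The Bochner--Martinelli formula for residues \cite[Ch.~5, \S1]{GH} shows that the contribution to $K^2$ is $r_p$.

Near $D_i$, let $\rho=\log|z|^2+\psi$ be the logarithm of the squared norm of the canonical section of $\mathcal O(D_i)$, and take $\sigma=\partial\rho/Y\rho$. This form is bounded, so $\sigma\wedge a$ contributes nothing. Also $\sigma\wedge\db\sigma=-(Y\rho)^{-2}\partial\rho\wedge\partial\db\psi$, and \eqref{e:pole} gives
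$$B\,\sigma\wedge\db\sigma=\Big(\frac{1-\alpha_i^2}2+O(|z|)\Big)\partial\rho\wedge\partial\db\psi .$$
Since $\int_{D_i}\partial\db\psi=2\pi i\,D_i^2$, the contribution is $(1-\alpha_i^2)D_i^2$.

Thus $K^2=\sum r_p+\sum(1-\alpha_i^2)D_i^2$. Transversality gives $K\cdot D_i=-D_i^2$, whence $K_\Delta^2=K^2-\sum(1-\alpha_i^2)D_i^2=\sum r_p$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:zariski}]
By a \emph{chain} we mean a sequence $C_1,\dots,C_r$ of smooth invariant rational curves, with negative definite intersection matrix, such that:
\begin{itemize}
\item $C_1$ contains exactly one singular point $p_1$. Either it misses $D$, and we put $\theta=1$, or it meets $D$ at a single point, on a curve $D_i$ with $\alpha_i>0$, and we put $\theta=\alpha_i$.
\item For $j\geq2$, $C_j$ misses $D$ and contains exactly two singular points, $p_{j-1}$ and $p_j$.
\item The points $p_j$ are distinct and non-degenerate.
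\end{itemize}
Let $d_0=1$, and let $d_j$ be the positive integer $\det(-C_a\cdot C_b)_{a,b\leq j}$. The divisors
$$V_j=\sum_{a\leq j}\frac{d_{a-1}}{d_{j-1}}\,C_a$$
are pairwise orthogonal, and $V_j^2=-d_j/d_{j-1}$. We have $K_\Delta\cdot C_1=-\theta$, and $K_\Delta\cdot C_j=0$ for $j\geq2$. By the Camacho--Sad formula, the index of $C_j$ at $p_j$ is $\mu/\lambda=-d_j/d_{j-1}$, where $\lambda$ is the eigenvalue along $C_j$.

The restriction of $Q$ to $C_j$ has at $p_j$ the form \eqref{e:pole}, with $\alpha^2$ replaced by $e_j=-2Q_Y(p_j)/\lambda^2$. A projective structure on $\PP^1$ whose only poles are at most double and lie at $0$ and $\infty$ is given by $c/z^2$. Its two exponents therefore agree. Hence $e_1=\theta^2$ and $e_{j+1}\mu^2=e_j\lambda^2$, so that
\begin{equation}\label{e:res}
e_j=\frac{\theta^2}{d_{j-1}^2},\qquad r_{p_j}=e_j\frac\lambda\mu=-\frac{\theta^2}{d_{j-1}d_j}.
\end{equation}

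\smallskip
\noindent\emph{Claim.} Every chain satisfies $\theta/d_r\leq1/2$.

\noindent\emph{Proof of the Claim.} Otherwise $\theta=d_r=1$. The chain then misses $D$ and contains a $(-1)$-curve $C_j$, since $d_r\geq r+1$ when all self-intersections are at most $-2$. Contract $C_j$; the structure extends by Hartogs' theorem. If $j=1$, then $K\cdot C_1=-1$ and we obtain a regular point. If $j\geq2$, then $K\cdot C_j=0$ and both indices along $C_j$ are negative, so we obtain a non-degenerate singular point with negative ratio of eigenvalues. Its residue is $r_{p_{j-1}}+r_{p_j}\leq0$, by Proposition~\ref{p:index}. In both cases the new model is adapted, contrary to minimality. \qed
\smallskip

Choose a family of pairwise disjoint chains with the largest total number of curves. Sums over $j$ now run over all curves of this family. Put
$$A=\sum_j\frac\theta{d_j}V_j,\qquad P=K_\Delta-A .$$
Then $P$ is orthogonal to the chains, and $A^2=\sum_jr_{p_j}$ by \eqref{e:res}. Proposition~\ref{p:index} and (A3) give
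$$P^2=K_\Delta^2-A^2=\sum_{p\text{ off the chains}}r_p\leq0 .$$
It therefore suffices to show that $P$ is nef.

Let $P'+A'$ be the Zariski decomposition of $K_\Delta$. We have $(A'-A)\cdot C_j=-P'\cdot C_j\leq0$, so $A'\geq A$ by negative definiteness. Hence $P$ is pseudo-effective.

Suppose that $P\cdot C<0$ for an irreducible curve $C$. It does not belong to a chain. Put $k_j=d_{j-1}\,C\cdot V_j$, a non-negative integer. The effective divisor $C^*=C+\sum_j(k_j/d_j)V_j$ is orthogonal to the chains, and $P\cdot C^*<0$. So $C^*$ is not nef, which means that $(C^*)^2<0$. Thus
\begin{equation}\label{e:ineq}
-C^2>\sum_j\frac{k_j^2}{d_{j-1}d_j},\qquad\text{whereas}\qquad A\cdot C=\sum_j\frac{\theta k_j}{d_{j-1}d_j}.
\end{equation}

If $C$ is not invariant and not contained in $D$, the tangency formula gives $K_\Delta\cdot C\geq K\cdot C\geq-C^2>A\cdot C$. If $C=D_i$, every chain that it meets has $\theta=\alpha_i$, and $K_\Delta\cdot C=-\alpha_iC^2\geq A\cdot C$. Both contradict $P\cdot C<0$.

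So $C$ is invariant. It can meet a chain only at its last point $p_r$, as the second separatrix; for that chain, $k_r=d_{r-1}$ and the other $k_j$ vanish. Call a branch of $C$ \emph{free} if it passes through a singular point of $\G$ off the chains. Let $m_b\geq1$ be the vanishing order of a generator along a free branch $b$, and let $g$ be the geometric genus of $C$. Computing the degree of $K$ on the normalization, we get
$$0>P\cdot C=2g-2+\sum_{b\text{ free}}m_b+\sum_{\text{chains met}}\Big(1-\frac\theta{d_r}\Big)+\sum_{C\cap D}(1-\alpha_i).$$
By the Claim and (A2), each term of the last two sums is at least $1/2$.

If there is no free branch, $C$ is smooth and the Camacho--Sad formula gives $-C^2=\sum d_{r-1}/d_r$, summed over the chains met. This contradicts \eqref{e:ineq}. Hence $g=0$, there is exactly one free branch, it has $m_b=1$, and the last two sums together contain at most one term, which is less than $1$. In particular $C$ is smooth. By \eqref{e:ineq} and the Camacho--Sad formula, the index of the free branch is negative. Its singular point is then non-degenerate, because at a saddle-node $m_b=1$ holds only for the strong separatrix, whose index is zero. Since $(C^*)^2<0$, the curve $C$ either prolongs a chain of the family or forms a new one. This contradicts maximality.
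\end{proof}

\section{Proofs for Theorems A, B and C}\label{s:proofs}

We first dispose of affine structures in the Hilbert modular case.

\begin{lemma}\label{l:hilbert}
A Hilbert modular foliation carries no uniformizable affine structure.
\end{lemma}

\begin{proof}
Consider any planar structure, on the model of Proposition~\ref{p:zariski}, and let $K=P_0+A_0$ be the Zariski decomposition of $K$. Since $P_0$ is nef, $P-P_0=A_0+\Delta-A$ is effective. So $0\leq P\cdot P_0\leq P^2=0$, and the Hodge index theorem gives $P\equiv cP_0$ with $c\geq1$.

The group $\Gamma$ has finite abelianization \cite[Ch.~IV]{Ma} and surjects onto $\pi_1(S)$, so $b_1(S)=0$. If $c>1$, a multiple of $P_0$ would thus be linearly equivalent to an effective divisor, contrary to $\kappa(K)=-\infty$. Hence $A=A_0+\Delta$. As $A$ is invariant, $\Delta=0$.

By Proposition~\ref{p:adapted}, two planar structures are therefore holomorphic on a common reduced model. Their difference is a section of $2K$, so they coincide. It follows that the charts of a uniformizable affine structure are M\"obius functions of $z_1$ on each leaf. Their pole is a holomorphic map $\xi:\HH\to\PP^1$ of the variable $z_2$, with $\xi(\gamma_2z_2)=\gamma_1\xi(z_2)$ for all $(\gamma_1,\gamma_2)\in\Gamma$.

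Both projections of $\Gamma$ are dense. So $\xi$ is not constant, and there are non-trivial elements of $\Gamma$ with $\gamma_2\to1$. The relation then forces $\gamma_1\to1$, contradicting discreteness.
\end{proof}

\begin{proof}[Proof of Theorem A]
Proposition~\ref{p:normal} and Theorem~\ref{t:main} show that $\fol_N$ is not of general type. The list follows from Theorem~\ref{t:class} and Lemma~\ref{l:hilbert}.

Fibrations have rational first integrals. In case (b), if there is no rational first integral, the Zariski closure of the flow is a commutative algebraic group with an open orbit. The foliation is then given by a closed rational $1$-form on the covering. The same holds for a turbulent foliation, after a base change which trivializes the elliptic fibration. These cases are thus Liouvillian integrable. Riccati foliations come from rank two linear systems, and Hilbert modular foliations are transversely projective \cite{MP}, which is the remaining assertion on first integrals.

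Conversely, let $\G$ be not of general type, and let $Q$ be a uniformizable structure for it. Take a rational vector field $Y$ generating $\G$ on $S\setminus\Sigma$, enlarging $\Sigma$ if necessary. On $(S\setminus\Sigma)\times\C^3\subset S\times\PP^3$, with coordinates $(h,h_1,h_2)$ on $\C^3$, put
$$X=h\Big(Y+h_1\frac\partial{\partial h}+h_2\frac\partial{\partial h_1}-\big(2Q_Yh_1+(YQ_Y)h\big)\frac\partial{\partial h_2}\Big).$$
The surface $N=S\times\{0\}$ is invariant, and $\fol_N=\G$. Along an orbit, $h$ solves equation \eqref{e:third} with $q=Q_Y$. So $hY=p(w)\,\partial/\partial w$, where $w$ is a chart of $Q$ and $\deg p\leq2$.

This vector field is complete on $\PP^1$. Along a path with $\int dT=0$, the continuation of $w$ therefore returns to its initial value. By uniformizability, the path projects to a loop with trivial monodromy. Hence $h$ returns to the same germ, and the path is closed. By Lemma~\ref{l:closed}, $X$ is semicomplete.
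\end{proof}

The first step of the next proof is a classical argument of Hartogs type, cf.~\cite{Sh}.

\begin{proof}[Proof of Theorem B]
Let $U$ be a small ball on which $X$ is holomorphic, and let $\sum a_k(p)t^k$ be an affine coordinate of the solution through $p\in U$. Let $R_j(p)$ be the radius of the largest disc about $0$ on which this series is meromorphic with at most $j$ poles. Hadamard's formula \cite{Ha} reads
$$u_m:=\limsup_{k\to\infty}\frac1{mk}\log\big|\det(a_{k+i+j})_{0\leq i,j<m}\big|=-\frac1m\sum_{j<m}\log R_j .$$
So $u_m$ decreases to $-\log R$, where $R$ is the radius of meromorphy. The upper regularization $u_m^*$ is plurisubharmonic or identically $-\infty$, and it equals $u_m$ outside a pluripolar set \cite{BT}. If $R=\infty$ on a non-pluripolar subset of $U$, then $\lim u_m^*\equiv-\infty$, so $R\equiv\infty$ on $U$. By connectedness, the solution through every point outside the poles of $X$ is meromorphic. In particular there is no bad path.

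Apply this conclusion to the field $\lambda^{-k}X$ of Section~\ref{s:normal}, on a projective compactification of the blow-up. The solutions of $X_0$ are then meromorphic. Projecting them, we find an entire curve tangent to $\fol_N$ through the generic point of $N$.

We may assume that $\fol_N$ has no rational first integral. By Jouanolou's theorem it has finitely many invariant curves. On a reduced model, the entire curve through a very general point is then Zariski dense, and it avoids the singular points and the invariant curves. By McQuillan's theorem (\cite{Mc1}, \cite[Ch.~9]{Br}), the Kodaira dimension of $\fol_N$ is $0$ or $1$. In view of the proof of Theorem~A, only Riccati foliations remain to be considered.

Up to birational equivalence, a special fiber of a Riccati foliation is of one of two kinds \cite[Ch.~4]{Br}. Either it is the quotient of a transverse fiber by a cyclic group of order $q$, or all its components are invariant after reduction. Give the corresponding point of the base the weight $q$ or $\infty$. Our entire curve omits the fibers of weight $\infty$, and its projection ramifies to an order divisible by $q$ over the points of weight $q$. So the base orbifold is not hyperbolic, and there are three possibilities.
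\begin{itemize}
\item The base is $\PP^1$ with at most two special points. The foliation is then transverse to a trivial $\PP^1$-bundle over $\C^*$, so it is a Riccati equation with Laurent polynomial coefficients.
\item The weights are $(2,2,\infty)$. A double covering reduces this to the previous case.
\item The orbifold is finitely covered by $\PP^1$ or by an elliptic curve. On the covering, the foliation is a suspension with abelian monodromy. This has a finite orbit, so there is an algebraic solution.
\end{itemize}
A Riccati equation which is linear, or has an algebraic solution, is integrated by quadratures. This leaves the equations \eqref{e:ric}.

Given such an equation, put $Y=\partial_z+(ay^2+by+c)\partial_y$. The field $zY$ on $M=N=\PP^1\times\PP^1$ has meromorphic solutions, so the equation occurs. Suppose that it has a Liouvillian first integral. By Singer's theorem \cite{Si}, there is a closed rational $1$-form $\xi$ with $d\omega=\xi\wedge\omega$, where $\omega=dy-(ay^2+by+c)dz$. The poles of $\xi$ in $\C^*\times\C$ are invariant curves, so there are none. Hence $\xi=dF+\gamma\,dz/z$, with $F\in\C[z^{\pm1},y]$ and $\gamma\in\C$. Contracting with $Y$ gives $YF+\gamma/z=2ay+b$. This is impossible, since $YF$ never has degree one in $y$.

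Finally, all solutions of $dy/dz=y^2+z$ are meromorphic on $\C$. An algebraic one would be rational, which is excluded by comparing degrees at infinity.
\end{proof}

\begin{proof}[Proof of Theorem C]
The functions annihilated by $H$ form the function field of a rational surface $S$. We may assume that $X$ is not collinear with $H$ and that the foliation $\G$ induced on $S$ has no rational first integral. For each rational $Y\neq0$ tangent to $\G$, there are rational functions $u$ on $\C^3$ and $\eta_Y$ on $S$ with
$$Hu=u,\qquad Xf=u\,Yf\quad\text{for }f\in\C(S),\qquad Xu=-\eta_Yu^2 .$$
The $\eta_Y$ define an affine structure whose charts are the time functions of $X$. It is uniformizable, as in Case~1 of Proposition~\ref{p:normal}. Let $Q$ be the associated projective structure. We make two observations.

(I) \emph{Suppose that $Yf=-\eta_Yf$, where $f\neq0$ and some power $f^l$ lies in $\C(S)$.} Then $(u/f)^l$ is a rational first integral of $X$. The equation says that $\eta_{fY}=0$.

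(II) \emph{Suppose that there is a non-constant $z\in\C(S)$ such that $\C(z)$ is algebraically closed in $\C(S)$, paths in $\PP^1$ avoiding a finite set lift to generic leaves, and $Q_Y\in\C(z)$ when $Yz=1$.} Then the theorem holds. Indeed, write $\eta=\eta_Y$.

If $\eta\in\C(z)$, it defines an affine structure on $\PP^1$, which is uniformizable because paths lift. By \cite[Proposition~6]{GR}, the form $\eta\,dz$ has only simple poles, with rational residues. So (I) applies to $f=\exp(-\int\eta\,dz)$.

If $\eta\notin\C(z)$, then $z,\eta,u$ is a transcendence basis of $\C(z_1,z_2,z_3)$. In this basis,
$$H=u\partial_u,\qquad X=u\big(\partial_z+(\tfrac12\eta^2+Q_Y(z))\partial_\eta-\eta u\partial_u\big).$$
The rational vector field $X^-=-2u^{-1}\partial_\eta$ satisfies the required relations.

\smallskip
Now take the model of Proposition~\ref{p:zariski}, on which $K_\Delta$ is not big. By Theorem~\ref{t:class} and Lemma~\ref{l:hilbert}, $\kappa(K)$ is $1$ or $0$.

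\emph{Case $\kappa(K)=1$.} Then $\G$ is transverse to the generic fiber of the Iitaka fibration $z:S\to\PP^1$. A multiple of $K$ is a fiber plus an effective divisor, so a horizontal component of $D$ would make $K_\Delta$ big. Hence, for $Yz=1$, the function $Q_Y$ is holomorphic and thus constant on the generic fiber. So (II) applies.

\emph{Case $\kappa(K)=0$.} Let $s$, $W$ and $S'$ be as in Theorem~\ref{t:class}(i). Locally $W=gY$, with $Y$ a generator, and $Yg/g$ is holomorphic because the zeros of $s$ are invariant. By \eqref{e:rule} and \eqref{e:pole}, $Q_W^ms^2$ and $(WQ_W)^ms^3$ are sections of $2m(K+D)$ and $3m(K+D)$. But $K+D$ is not big, since
$$2K_\Delta=(K+D)+K+(2\Delta-D),$$
and the last two terms are $\mathbb Q$-effective. Hence $Q_W$ and $WQ_W$ are algebraically dependent.

Suppose that $Q_W$ is not constant. The algebraic closure $\mathbf k$ of $\C(Q_W)$ in $\C(S')$ is then stable under $W$. By L\"uroth's theorem, $\mathbf k\cap\C(S)=\C(z)$ for some $z$. For $Y=W/Wz$, rule \eqref{e:rule} gives $Q_Y\in\mathbf k\cap\C(S)$. Paths lift because $W$ is complete, so (II) applies.

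Suppose finally that $Q_W=-c^2/2$ is constant, so that $W\eta_W=(\eta_W^2-c^2)/2$. If $\eta_W$ is not constant, put $f=1/(\eta_W^2-c^2)$; if $\eta_W=0$, put $f=1$. In both cases $\eta_{fW}=0$. As there is no first integral, this equation determines $fW$ up to a constant. The deck group therefore multiplies $fW$ by roots of unity, and (I) applies.

There remains the case $\eta_W=\pm c\neq0$. The deck group preserves the affine structure, so it fixes $W$, and $S'$ is rational. The charts are $e^{\pm c\tau}$, where $\tau$ is the time of $W$. By uniformizability, the flow of $W$ has period $2\pi i/c$. A periodic one-parameter subgroup of the linear algebraic group ${\rm Aut}^0(S')$ is an algebraic torus. Then $\G$ has a rational first integral, a contradiction.
\end{proof}

\section{Final comments}

The first assertion of Theorem~B has no analogue for single-valued solutions, and in Theorem~A an open set of such solutions would not suffice. Take a non-isotrivial fibration of genus two, which is a foliation of general type, and a rational projective structure along it which is Fuchsian on one smooth fiber. On nearby fibers the structure is quasi-Fuchsian, hence uniformizable. The vector field built in the proof of Theorem~A then has an open set of single-valued solutions and an invariant surface of general type.

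Theorem~A is also specific to surfaces. Deroin and Guillot \cite{DG2} exhibit foliations of general type with uniformizable projective structures on odd-dimensional projective manifolds. The same construction realizes them on invariant subvarieties of semicomplete vector fields.

Theorem~C, together with \cite[Corollary~D]{GR}, shows that a semicomplete vector field as in that theorem is of Halphen type whenever a solution has a natural boundary. Whether this holds in dimension three without quasihomogeneity, a question raised in \cite[\S2.3]{G2}, is not settled here.

\begin{thebibliography}{HKM}

\bibitem[BT]{BT} E. Bedford, B. A. Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. 149 (1982), 1--40.

\bibitem[Br]{Br} M. Brunella, \emph{Birational geometry of foliations}, IMPA Monographs 1, Springer, 2015.

\bibitem[DG1]{DG1} B. Deroin, A. Guillot, \emph{Foliated affine and projective structures}, Compos. Math. 159 (2023); arXiv:2104.04878.

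\bibitem[DG2]{DG2} B. Deroin, A. Guillot, \emph{Uniformizable foliated projective structures along singular foliations}, Math. Z. 311 (2025), 85; arXiv:2501.04626.

\bibitem[ERR]{ERR} A. Elshafei, J. C. Rebelo, H. Reis, \emph{Uniformizable singular projective structures on Riemann surface orbifolds}, arXiv:2202.05646.

\bibitem[GH]{GH} P. Griffiths, J. Harris, \emph{Principles of algebraic geometry}, Wiley, 1978.

\bibitem[G1]{G1} A. Guillot, \emph{Sur les \'equations d'Halphen et les actions de ${\rm SL}_2(\C)$}, Publ. Math. IH\'ES 105 (2007), 221--294.

\bibitem[G2]{G2} A. Guillot, \emph{Quadratic differential equations in three variables without multivalued solutions: Part I}, SIGMA 14 (2018), 122.

\bibitem[G3]{G3} A. Guillot, \emph{Meromorphic vector fields with single-valued solutions on complex surfaces}, Adv. Math. 354 (2019), 106742.

\bibitem[GR]{GR} A. Guillot, J. C. Rebelo, \emph{Semicomplete meromorphic vector fields on complex surfaces}, J. Reine Angew. Math. 667 (2012), 27--65.

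\bibitem[Ha]{Ha} J. Hadamard, \emph{Essai sur l'\'etude des fonctions donn\'ees par leur d\'eveloppement de Taylor}, J. Math. Pures Appl. (4) 8 (1892), 101--186.

\bibitem[HKM]{HKM} M. Hukuhara, T. Kimura, T. Matuda, \emph{\'Equations diff\'erentielles ordinaires du premier ordre dans le champ complexe}, Math. Soc. Japan, 1961.

\bibitem[Ma]{Ma} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[Mc1]{Mc1} M. McQuillan, \emph{Diophantine approximations and foliations}, Publ. Math. IH\'ES 87 (1998), 121--174.

\bibitem[Mc2]{Mc2} M. McQuillan, \emph{Canonical models of foliations}, Pure Appl. Math. Q. 4 (2008), 877--1012.

\bibitem[MP]{MP} L. G. Mendes, J. V. Pereira, \emph{Hilbert modular foliations on the projective plane}, Comment. Math. Helv. 80 (2005), 243--291.

\bibitem[Ne]{Ne} Z. Nehari, \emph{The Schwarzian derivative and schlicht functions}, Bull. Amer. Math. Soc. 55 (1949), 545--551.

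\bibitem[Re]{Re} J. C. Rebelo, \emph{Singularit\'es des flots holomorphes}, Ann. Inst. Fourier 46 (1996), 411--428.

\bibitem[RR]{RR} J. C. Rebelo, H. Reis, \emph{Integrability of vector fields and meromorphic solutions}, Mosc. Math. J. 23 (2023), 591--624.

\bibitem[Sh]{Sh} B. Shiffman, \emph{Separate analyticity and Hartogs theorems}, Indiana Univ. Math. J. 38 (1989), 943--957.

\bibitem[Si]{Si} M. F. Singer, \emph{Liouvillian first integrals of differential equations}, Trans. Amer. Math. Soc. 333 (1992), 673--688.

\end{thebibliography}

\end{document}
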